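\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathbf P}
\newcommand{\IP}{\{\mathbf{I-P}\}}
\newcommand{\one}{\mathbf 1}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}
\title[Decay of large solutions]{Decay of large solutions of the Boltzmann equation\\ with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo and Wang obtained optimal decay rates for small smooth perturbations of a Maxwellian in $\R^3$ with data in $\dot H^{-s}$, $s<3/2$. For the hard-sphere Boltzmann equation we replace smallness by a single condition, which is also necessary: the mass density stays bounded. Under this condition, a solution with arbitrarily large data, possibly containing vacuum, is global. All its spatial derivatives, including the highest, decay at the rate of the heat equation for $0\le s\le5/2$. In particular, such a solution can break down only if its density becomes unbounded. The main step is a bound on velocity moments that is uniform in time. It combines a global space-time estimate with the fact that colliding particles are scattered onto spheres.
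\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large time behavior of the hard-sphere Boltzmann equation
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=Q^+(F,F)-\nu_FF,\qquad F|_{t=0}=F_0=\mu+\sqrt\mu f_0,
\end{equation}
where $x,v\in\R^3$ and $\mu=e^{-|v|^2/2}$. Guo and Wang \cite{GW} considered small smooth $f_0\in L^2_v\dot H^{-s}_x$ with $0\le s<3/2$. They showed that this negative norm stays bounded, and that the derivatives of order $\ell$ of the perturbation decay in $L^2$ like $(1+t)^{-(\ell+s)/2}$. We ask which large solutions behave in the same way. The answer involves only the mass density
\[
\rho(t,x)=\int_{\R^3}F(t,x,v)\,dv:
\]
they are exactly the solutions for which $\rho$ is bounded. A short computation shows how the density can control a much stronger norm.

\medskip
\noindent\textbf{Notation 1.} We write $\T=\partial_t+v\cdot\nabla_x$, $\jv=(1+|v|^2)^{1/2}$ and $\Lambda=(-\Delta_x)^{1/2}$. The symbol $\nabla^\ell$ denotes the spatial derivatives of order $\ell$, and $|\cdot|_p$ is the norm of $L^p(dv)$. Suprema are essential suprema. We write $A\lesssim A'$ for $A\le CA'$. In Sections 3 and 4 constants may depend on the data and on the bound for $\rho$, but never on time.

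\begin{proposition}\label{toy}
If $F\ge0$ is a bounded solution of \eqref{B} on $[0,T]$ and $\rho\le\bar\rho$, then
\[
\norm{F(t)}_{L^\infty}^{1/3}\le\norm{F_0}_{L^\infty}^{1/3}+C\bar\rho^{4/3}t .
\]
\end{proposition}

\begin{proof}
Since $|F|_2^2\le\rho|F|_\infty$, the estimate \eqref{Ginf} gives $Q^+(F,F)\lesssim\bar\rho^{4/3}|F|_\infty^{2/3}$. Discard the loss term, integrate along characteristics, and solve the resulting integral inequality.
\end{proof}

\begin{Remark}
This argument leaves two difficulties. It gives no decay in $v$, so it does not prevent the temperature, and with it the collision frequency, from blowing up. It also gives a bound that grows in time, and near vacuum the loss term is of no help. Most of the paper deals with these two points.
\end{Remark}

Section 2 states the main theorem and compares it with earlier work. Section 3 derives the uniform bounds, and Section 4 turns them into decay rates. The Appendix contains the estimates of the collision operator and the local theory.

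\section{Main results}

Let $d\sigma$ be the uniform probability measure on $\mathbb S^2$, and put
\[
B=2\pi|v-v_*|,\qquad v',\,v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\,\sigma .
\]
The hard-sphere operator is $Q(A,G)=Q^+(A,G)-A\nu_G$, where
\[
Q^+(A,G)=\iint B\,A(v')G(v_*')\,d\sigma dv_*,\qquad \nu_G=\int B\,G(v_*)\,dv_* .
\]
The gain term $Q^+$ is symmetric in its arguments, and $\nu:=\nu_\mu$ is comparable to $\jv$. We write $F=\mu+h$. The hydrodynamic part $\PP h$ is the element of $\mathrm{span}\{\mu,v\mu,|v|^2\mu\}$ with the same mass, momentum and energy as $h$.

\medskip
\noindent\textbf{Notation 2.} For a weight $w=e^{a|v|^2}$, $a>0$, set $|h|_w=|wh|_2$ and $|h|_\pm=|\nu^{\pm1/2}wh|_2$. The $L^2_x$ norms of these quantities are $\norm h_w$ and $\norm h_\pm$. Let $\mathcal X_a=\{h:wh\in L^2_vH^N_x\}$. A \emph{solution} on $[0,T]$ is one with $h\in C([0,T];\mathcal X_a)$ for some $a>0$.

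\medskip
By Lemma \ref{local}, each $f_0\in L^2_vH^N_x$, $N\ge2$, generates a unique maximal solution on an interval $[0,T^*)$.

\begin{theorem}\label{main}
Let $N\ge2$ and $F_0=\mu+\sqrt\mu f_0\ge0$, with $f_0\in L^2_vH^N_x$ of any size. Suppose that the maximal solution $F=\mu+h$ satisfies
\begin{equation}\label{rho}
\bar\rho:=\sup_{0\le t<T^*,\ x\in\R^3}\rho(t,x)<\infty .
\end{equation}
Then $T^*=\infty$, and there are $a_0,c,C>0$ such that
\begin{equation}\label{gauss}
F(t,x,v)\le Ce^{-ct}F_0(x-tv,v)+Ce^{-a_0|v|^2}.
\end{equation}
Let $w=e^{a|v|^2}$ with $0<a<a_0/2$. If $f_0\in L^2_v\dot H^{-s}_x$ for some $s\in[0,5/2]$, then for all $t\ge0$
\begin{align}
\norm{\nabla^\ell h(t)}_w^2&\le C(1+t)^{-(\ell+s)},&&\ell=0,\dots,N,\label{decay}\\
\norm{\nabla^\ell\IP h(t)}_w^2&\le C(1+t)^{-(\ell+1+s)},&&\ell=0,\dots,N-1.\label{micro}
\end{align}
Moreover,
\begin{equation}\label{neg}
\sup_{t\ge0}\norm{\Lambda^{-s}\PP h(t)}_w<\infty\ \text{ if }s<\tfrac52,\qquad
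\sup_{t\ge0}\norm{\Lambda^{-s}h(t)}_w<\infty\ \text{ if }s<\tfrac32 .
\end{equation}
\end{theorem}

\begin{Remark}
The case $s=0$ requires nothing more of the data, and \eqref{decay} implies \eqref{rho} by Sobolev embedding. So \eqref{rho} is necessary and sufficient for the conclusion. The theorem also contains a continuation criterion:
\[
T^*<\infty\quad\Longrightarrow\quad\limsup_{t\uparrow T^*}\norm{\rho(t)}_{L^\infty}=\infty .
\]
No lower bound on $\rho$ is assumed, and no bound on the local velocity, temperature or entropy.
\end{Remark}

\begin{Remark}
The Boltzmann theorem of \cite{GW} takes $N\ge3$, $s<3/2$, and $f_0$ small in $L^2_vH^N_x$ and in a $\nu$-weighted norm. It reaches $\ell\le N-1$ in \eqref{decay} and $\ell\le N-2$ in \eqref{micro}. Those solutions satisfy \eqref{rho}.

Our result has two limitations. The Gaussian weight $w$ is weaker than the weight $\mu^{-1/2}$ of \cite{GW}; this allows for a solution that becomes much hotter than $\mu$. We also do not decide whether \eqref{rho} holds for all data.
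\end{Remark}

The proof has four steps. First, entropy dissipation and a Strichartz estimate show that the set of $(t,x)$ where $F$ is far from $\mu$ has finite measure.

Second, we bound the velocity moments of the part of $F$ lying above a fixed profile. Up to harmless terms, these moments grow only through collisions between two fast particles. The fast particles have small total mass, by the entropy inequality, and bounded density, by \eqref{rho}. After a collision they spread over expanding spheres. Two spheres overlap little, so fast particles seldom meet again. This gives moment bounds that lose an arbitrarily small power of $\sup_{t,x}|F|_2$.

Third, the moment bounds give a lower bound on $\nu_F$ outside a set of times of controlled measure. The sublinear estimate behind Proposition \ref{toy} then closes uniformly in time, and \eqref{gauss} follows by comparison.

Finally, $h$ tends to zero uniformly in $x$. This is enough to absorb the nonlinearity at every derivative level.

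We close this section with earlier work. For small solutions, the negative norm method of \cite{GW} was carried to Besov spaces by Sohinger and Strain \cite{SS} and to critical regularity by Liu, Shou and Xu \cite{LSX}. Indices up to $5/2$ already occur in \cite{SS}, for hard potentials without cutoff. Duan, Huang, Wang and Yang \cite{DHWY} allow large amplitudes but require small relative entropy.

For general large solutions, Desvillettes and Villani \cite{DV} proved convergence to equilibrium for a confined gas under uniform smoothness, moment and positivity bounds. Without cutoff, on the torus, Imbert and Silvestre \cite{IS} reduced these hypotheses to upper bounds on the mass, energy and entropy densities and a lower bound on the mass density. Recent conditional results include the kinetic concentration criterion of He, Jiang, Kim, Lee and Park \cite{HJKLP} and the low-regularity theory of Lee \cite{Lee}. We know of no earlier result for \eqref{B} that assumes only an upper bound on $\rho$. For the compressible Navier--Stokes equations, the analogous questions are treated in \cite{SWZ} (continuation) and \cite{HHW} (decay).

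Several tools are borrowed. The relaxation estimate in Lemma \ref{point} is a form of one of Golse and Saint-Raymond \cite{GSR}. The moment inequality goes back to Povzner \cite{Po}, and pointwise comparison to Carleman \cite{Ca} and Gamba, Panferov and Villani \cite{GPV}. The $L^2$ bound for superpositions of spheres is familiar from problems of Kakeya type \cite{KW}. The change of weight in Lemma \ref{linear} follows Gualdani, Mischler and Mouhot \cite{GMM}.

\section{Uniform estimates}

In this section $F$ is the solution of Theorem \ref{main}. We put $\Phi_0(v)=\sup_xF_0(x,v)$. By Sobolev embedding, $\mu^{-1/2}\Phi_0\in L^2_v$.

\subsection{Space-time estimates}

Let
\[
q=\sqrt{F'F_*'}-\sqrt{FF_*},\qquad d(t,x,v)=\iint Bq^2\,d\sigma dv_*,\qquad D(t,x)=\int d\,dv .
\]
By Lemma \ref{local},
\begin{equation}\label{H}
\iint\Big(F\log\frac F\mu-F+\mu\Big)(t)\,dxdv+\int_0^t\!\!\int D\,dxd\tau\le\norm{f_0}_{L^2}^2 .
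\end{equation}
We have $F'F_*'-FF_*=q^2+2q\sqrt{FF_*}$ and $FF_*\le2F'F_*'+2q^2$. With \eqref{Gpot}, these give
\begin{equation}\label{Qd}
|Q(F,F)|\le d+2\sqrt{F\nu_Fd},\qquad F\nu_F\le2Q^+(F,F)+2d,\qquad\int\frac{F\nu_F}{\jv}\,dv\lesssim1+D .
\end{equation}

Write $|\cdot|_{p,\mu}$ for the norm of $L^p(\mu\,dv)$, and $|\cdot|_{2,\nu\mu}$ for that of $L^2(\nu\mu\,dv)$. Let $\phi=\sqrt{F/\mu}-1$, and let $g$ be $F/\mu-1$ truncated to $[-\frac12,\frac12]$. For a small absolute constant $c_0$, define
\[
\A(t,x)=\{v:|F-\mu|\ge\mu/2\},\qquad\B=\{(t,x):|\phi|_{2,\mu}>c_0\},\qquad Z=D+|g|_{1,\mu}^4 .
\]
The integrand in \eqref{H} dominates $\mu\phi^2$. Hence the time slices of $\B$ have uniformly bounded measure.

\begin{lemma}\label{point}
Outside $\B$ we have $\nu_F\gtrsim\jv$ for all $v$, and $Q^+(F,F)\gtrsim1$ for $|v|\le1$. At almost every $(t,x)$,
\begin{equation}\label{Z}
\one_\B+\int_\A(F+\mu)\,dv+\int_{\A^c}\mu^{1/4}g^4F\nu_F\,dv\lesssim Z .
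\end{equation}
\end{lemma}

\begin{proof}
\emph{Points outside $\B$.} Here $\int_\A\mu\lesssim c_0^2$. So $F\ge\mu/2$ on half of the unit ball, which gives $\nu_F\gtrsim\jv$. Also
\[
4Q^+(F,F)\ge\nu\mu-2Q^+(\mu\one_\A,\mu),
\]
and the last term is $O(c_0^{4/3})$ by \eqref{Ginf}. This proves the lower bounds.

Write $\phi=\phi^0+\phi^\perp$, where $\phi^0$ is the $L^2(\mu\,dv)$ projection on the span of $1,v,|v|^2$. The identity
\[
q/\sqrt{\mu\mu_*}=(\phi'+\phi_*'-\phi-\phi_*)+\phi'\phi_*'-\phi\phi_*
\]
and the coercivity \eqref{gap} give $|\phi^\perp|_{2,\nu\mu}^2\lesssim D+|\phi|_{2,\mu}^2|\phi|_{2,\nu\mu}^2$. For small $c_0$ we absorb a term and get
\[
|\phi^\perp|_{2,\nu\mu}^2\lesssim D+|\phi|_{2,\mu}^4 .
\]
All norms of $\phi^0$ are equivalent, and $|\phi|\lesssim|g|+\phi^2$. Therefore
\[
|\phi|_{2,\mu}\lesssim|\phi|_{1,\mu}+|\phi^\perp|_{2,\mu}\lesssim|g|_{1,\mu}+\sqrt D+|\phi|_{2,\mu}^2 .
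\]
Absorbing again and using $|\phi|_{2,\mu}\le1$, we find $|\phi|_{2,\mu}^4\lesssim Z$. Both $g^4$ and $(1+F/\mu)\one_\A$ are $\lesssim\min\{\phi^2,\phi^4\}\lesssim(\phi^0)^4+(\phi^\perp)^2$. Thus
\[
\int\nu\mu g^4\,dv+\int_\A\nu(F+\mu)\,dv\lesssim Z .
\]
In particular $\nu_F\lesssim\jv(1+Z)$, and \eqref{Z} follows since $|g|\le1/2$.

\emph{Points in $\B$.} By \eqref{rho} and \eqref{Qd}, the left side of \eqref{Z} is $\lesssim1+D$. So it suffices to show that, for some small $\eta>0$, $Z\le\eta$ implies $|\phi|_{2,\mu}\le c_0$.

If $Z\le\eta$, then $\int_\A\mu\le2\eta^{1/4}$. As above, $\nu_{F\one_{|v|\le1}}\gtrsim\jv$. By symmetry and \eqref{Qd},
\[
\int\jv F\,dv\lesssim\int_{|v|\le1}F\nu_F\,dv\lesssim1,\qquad\jv F\lesssim Q^+(F,F)+d .
\]
Hence $F=F_1+F_2$ with $F_i\ge0$, $F_1\lesssim Q^+(F,F)$ and $\int\jv F_2\lesssim\eta$. By \eqref{Gpot} and \eqref{G2}, $|Q^+(F_1,F)|_2\lesssim1$. Also $|Q^+(F_2,F)|_1\lesssim\eta$. Using $F\lesssim Q^+(F,F)+d$ once more, we obtain for every $V\ge1$
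\[
\int_\A F\,dv\lesssim V^{-1}+\eta+|\A\cap\{|v|\le V\}|^{1/2}\lesssim V^{-1}+e^{V^2/4}\eta^{1/8}.
\]
Since $|\phi|_{2,\mu}^2\lesssim|g|_{1,\mu}+\int_\A F$, we conclude by taking $V$ large and then $\eta$ small.
\end{proof}

\begin{lemma}\label{L4}
We have $\displaystyle\int_0^{T^*}\!\!\int Z\,dxdt\lesssim1$.
\end{lemma}

\begin{proof}
For $T<T^*$ let $Y=\int_0^T\!\int|g|_{1,\mu}^4\,dxdt$, which is finite by \eqref{H}. Put $g^*(x,v)=\sup_{t\le T}|g(t,x+tv,v)|$. By H\"older's inequality,
\[
|g|_{1,\mu}^{12/5}(t,x)\lesssim\int\mu\,g^*(x-tv,v)^{12/5}\,dv .
\]
So \eqref{Str} gives $Y^{3/4}\lesssim\iint\mu^{5/4}(g^*)^3\,dxdv$.

Along characteristics, $\T g=\mu^{-1}\one_{\A^c}Q(F,F)$. Using \eqref{H}, \eqref{Qd}, Cauchy--Schwarz and \eqref{Z}, we get
\[
Y^{3/4}\lesssim1+\int_0^T\!\!\iint_{\A^c}\mu^{1/4}g^2\big(d+\sqrt{F\nu_Fd}\big)\lesssim1+\Big(\int_0^T\!\!\int Z\Big)^{1/2}\lesssim1+Y^{1/2}.
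\]
Hence $Y\lesssim1$.
\end{proof}

\subsection{Evolution of velocity moments}\label{smom}

Fix $k\ge4$, and let $n=\max\{n_0,k+6\}$ with $n_0$ from Lemma \ref{barrier}. Constants may now depend on $k$. Let $\omega=b\jv^{-n}$, with $b$ so large that $\omega\ge e^2\sqrt\mu$. Define
\[
F^\flat=\min\{F,\omega\},\qquad E=F-F^\flat,\qquad E_V=E\one_{|v|\ge V},\qquad e_V=\int E_V\,dv .
\]
Where $E>0$, we have $v\in\A$ and $\log(F/\mu)\ge2+|v|^2/4$. So \eqref{H}, \eqref{Z} and Lemma \ref{L4} give
\begin{equation}\label{E0}
\sup_t\iint\jv^2E\,dxdv+\int_0^{T^*}\!\!\iint_{E>0}F\,dxdvdt\lesssim1 .
\end{equation}
For a fixed $T<T^*$, set
\begin{gather*}
\lambda=1+\sup_{t\le T,\,x}|F|_2,\qquad P_V=\int_0^T\!\!\int e_V^2\,dxdt,\\
X=1+\sup_{t\le T}\iint|v|^kE\,dxdv+\int_0^T\!\!\iint\rho\,|v|^{k+1}E\,dxdvdt .
\end{gather*}
These are finite, since $h\in C([0,T];\mathcal X_a)$ and $E\lesssim h^2/\omega$.

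Along characteristics,
\begin{equation}\label{Eeq}
\T E+\nu_FE\le Q^+(E,E+2F^\flat)+R,\qquad R=\one_{E>0}\big(Q^+(F^\flat,F^\flat)-\nu_F\omega\big)_+ .
\end{equation}
By Lemma \ref{barrier} and Lemma \ref{point}, there is $V_1\ge2$ such that
\begin{equation}\label{R}
R\lesssim\jv^{4-2n}\one_{E>0},\qquad R=0\quad\text{if }(t,x)\notin\B\text{ and }|v|\ge V_1 .
\end{equation}

\begin{lemma}\label{povzner}
We have $X\lesssim1+\sum_VV^{k+1}P_V$, the sum being over $V=1,2,4,\dots$
\end{lemma}

\begin{proof}
Let $J=\int(|v'|^k+|v_*'|^k)\,d\sigma$. If $v_*=0$, then $|v'|^2/|v|^2$ is uniformly distributed on $[0,1]$, so $J=\frac4{k+2}|v|^k\le\frac23|v|^k$. By continuity and homogeneity, $J\le\frac34|v|^k$ when $|v_*|/|v|$ is small. It follows that, for all $v,v_*$,
\[
B(J-|v|^k)\le-c|v|^{k+1}+C|v_*|^{k+1}.
\]
Consequently
\begin{align*}
&\int|v|^k\big(Q^+(E,E+2F^\flat)-\nu_FE\big)\,dv\\
&\quad=\iint B(J-|v|^k)EF^\flat_*+\iint_{|v_*|\le|v|}B(J-|v|^k-|v_*|^k)EE_*\\
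&\quad\le-\frac c2\,\rho\int|v|^{k+1}E+C\int E+C\iint\min\{|v|,|v_*|\}^{k+1}EE_* .
\end{align*}
The last integral is $\lesssim\int E+\sum_VV^{k+1}e_V^2$. By \eqref{R}, $|v|^kR\lesssim F\one_{E>0}$. Now integrate \eqref{Eeq} against $|v|^k$ and use \eqref{E0}.
\end{proof}

The next lemma is the main step. It says that encounters between fast particles are rare.

\begin{lemma}\label{fast}
For every sufficiently small $\eps>0$ and all $V\ge V_1$,
\[
V^{k+1}P_V\le C_\eps\lambda^\eps V^{-1/7}X .
\]
\end{lemma}

\begin{proof}
Extend $E$ by zero for $t>T$. Put $M(t)=\int e_{V/2}\,dx$ and $S(t)=\int\rho\,e_{V/2}\,dx$. By \eqref{E0} and the definition of $X$,
\begin{equation}\label{MS}
S\lesssim M\lesssim\min\{V^{-2},XV^{-k}\},\qquad\int M\,dt\lesssim1,\qquad\int S\,dt\lesssim XV^{-k-1}.
\end{equation}

\emph{Step 1: the last collision.} Two particles slower than $V/2$ cannot produce one of speed $V$. So for $|v|\ge V$, \eqref{Eeq} gives
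\[
\T E\le2Q^+(E_{V/2},F)+2Q^+(E-E_{V/2},\omega)+R .
\]
By \eqref{plane} and \eqref{R}, the last two terms are $\lesssim\jv^{1-n}\zeta(t,x)$, where $\zeta=\one_\B+\int E\,dv$. This function is bounded in $L^1_x\cap L^\infty_x$ uniformly in time, so
\[
\int_{|v|\ge V}\jv^{1-n}\zeta(t,x-\tau v)\,dv\lesssim V^{4-n}\min\{1,\tau^{-3}\}.
\]
The initial data contribute at most $\int_{|v|\ge V}\Phi_0\lesssim V^{4-n}$ to $e_V$. Define
\[
\varrho_{t,\tau}(x)=\int Q^+(E_{V/2},F)(t,x-\tau v,v)\,dv .
\]
Integration along characteristics yields $e_V(t')\lesssim V^{4-n}+\int_0^{t'}\varrho_{t,t'-t}\,dt$. We multiply by $e_V(t')$, integrate, and use $n\ge k+6$:
\begin{equation}\label{PV}
P_V\lesssim V^{-k-2}+\int_0^T\!\!\int_0^\infty\!\!\int\varrho_{t,\tau}(x)\,e_V(t+\tau,x)\,dxd\tau dt .
\end{equation}

\emph{Step 2: short flights.} Separating $|v_*|\le|v|$ from $|v_*|>|v|$, and using $F\le\omega+E$ in the second case, we find
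\[
\iint BE_{V/2}F_*\,dvdv_*\lesssim e_{V/2}+\rho\int|v|E_{V/2}\,dv .
\]
Hence $\iint\varrho_{t,\tau}\,dxdt\lesssim X$ for each $\tau$. As $e_V\le\bar\rho$, the range $\tau\le\tau_0:=V^{-k-2}$ contributes $O(V^{-k-2}X)$ to \eqref{PV}.

\emph{Step 3: an $L^2$ bound.} Fix $t$, and let $d\mathfrak m=E_{V/2}(t,y,u)F(t,y,u_*)\,dydudu_*$. By \eqref{weak},
\[
\varrho_{t,\tau}=\frac{4\pi}\tau\int r\,\varsigma_{z,r}\,d\mathfrak m,\qquad z=y+\tau\frac{u+u_*}2,\quad r=\tau\frac{|u-u_*|}2,
\]
where $\varsigma_{z,r}$ is the uniform probability measure on the sphere with center $z$ and radius $r$. For any $\delta>0$, Lemma \ref{spheres} gives
\[
\tau^2\norm{\varrho_{t,\tau}}_{L^2}^2\lesssim\iint\Big(\frac{\delta^{-\eps}}{|z-\tilde z|^{1-\eps}}+\frac{\one_{|z-\tilde z|\le\delta}}{|z-\tilde z|}\Big)\,d\mathfrak m\,d\tilde{\mathfrak m},
\]
where tildes mark a second copy of the variables.

We average over $\tau\in[L,2L]$. For any vectors $p,p'$ we have $|p+\tau p'|\ge\big||p|-\tau|p'|\big|$, and therefore
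\[
\frac1L\int_L^{2L}|p+\tau p'|^{\eps-1}\,d\tau\le C_\eps|p|^{\eps-1}.
\]
So in the first term we may replace $z-\tilde z$ by $y-\tilde y$. The $y$-marginal of $\mathfrak m$ has density $\rho e_{V/2}\le\bar\rho^2$ and mass $S\lesssim1$. The first term is thus $\lesssim\delta^{-\eps}S^{1+(2+\eps)/3}\lesssim\delta^{-\eps}S^{5/3}$.

In the second term, Cauchy--Schwarz bounds the integral in $u_*$ by $C\lambda\tau^{-3/2}\delta^{1/2}$. The other integrals give $MS\lesssim M^2$. Altogether,
\begin{equation}\label{cone}
\Big(L\int_L^{2L}\norm{\varrho_{t,\tau}}_{L^2}^2\,d\tau\Big)^{1/2}\lesssim\delta^{-\eps/2}S(t)^{5/6}+\lambda^{1/2}L^{-3/4}\delta^{1/4}M(t).
\end{equation}

\emph{Step 4: long flights.} Let $M_L(t)=L^{-1}\int_L^{2L}M(t+\tau)\,d\tau$. By \eqref{MS},
\[
\int M_L\,dt\lesssim1,\qquad M_L\lesssim XV^{-k},\qquad M_L\lesssim\min\{V^{-2},L^{-1}\}.
\]
Since $\norm{e_V}_{L^2_x}^2\le\bar\rho M$, the range $L\le\tau\le2L$ contributes to \eqref{PV} at most a constant times the integral in $t$ of $M_L^{1/2}$ times \eqref{cone}. By H\"older's inequality and the three bounds on $M_L$,
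\[
\int S^{5/6}M_L^{1/2}\,dt\le\Big(\int S\Big)^{5/6}\Big(\int M_L^3\Big)^{1/6}\lesssim XV^{-k-5/6}\min\{V^{-2},L^{-1}\}^{1/6}.
\]
Take $\delta=\lambda^{-2}V^{-7(k+2)}$ and sum over $L=2^j\tau_0$, $j\ge0$. The second term of \eqref{cone} contributes $\lesssim\lambda^{1/2}\tau_0^{-3/4}\delta^{1/4}=V^{-k-2}$. The first contributes
\[
\lesssim\lambda^\eps V^{7(k+2)\eps/2}\,XV^{-k-7/6}\log V .
\]
For small $\eps$ this proves the lemma.
\end{proof}

By \eqref{E0}, $P_V\lesssim1$ for every $V$. In Lemma \ref{povzner} we use this bound for $V\le V_0$, and Lemma \ref{fast} for $V>V_0$, where $V_0$ is a large multiple of $\lambda^{7\eps}$. The second part of the sum is absorbed, leaving $X\lesssim V_0^{k+1}$. After renaming $\eps$, we have proved that
\begin{equation}\label{X}
X\le C_{k,\eps}\lambda^\eps\qquad\text{for all }k\ge4,\ \eps>0,\ T<T^* .
\end{equation}

\subsection{Pointwise estimates}

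\begin{lemma}\label{damp}
We have $F\le\Phi_0+C$ and $\lambda\lesssim1$, uniformly in $T<T^*$. Moreover, there is $T_1\in(0,\infty)$ such that $\nu_F\gtrsim\jv$ whenever $T_1\le t<T^*$.
\end{lemma}

\begin{proof}
Take $k=4$ and $m=\int\jv E\,dv$. Then $m^5\le\rho^4\int\jv^5E\,dv$. By \eqref{X}, \eqref{Z} and Lemma \ref{L4},
\begin{equation}\label{m5}
\int_0^T\!\!\int(m^5+\one_\B)\,dxdt\lesssim\lambda^\eps .
\end{equation}
Call $t\ge1$ \emph{quiet} if $\int_{t-1}^t\int(m^5+\one_\B)\le\eta_0$, where $\eta_0$ is a small constant. The times in $[0,T]$ that are not quiet have measure $\lesssim\lambda^\eps$.

We claim that $\nu_F\gt\!\!\!\!\phantom{\sim}c\jv$ at quiet times, for some $c>0$. The equation gives
\[
F(t,x,v)\ge\exp\Big(-\int_0^1\nu_F(t-\tau,x-\tau v,v)\,d\tau\Big)\int_{1/2}^1Q^+(F,F)(t-\tau,x-\tau v,v)\,d\tau .
\]
For $|v|\le1$ we have $\nu_F\lesssim1+m$, and
\[
\int_{|v|\le1}\int_0^1m(t-\tau,x-\tau v)\,d\tau dv\lesssim\int_0^1\tau^{-3/5}\norm{m(t-\tau)}_{L^5}\,d\tau\lesssim\eta_0^{1/5}.
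\]
The pairs $(\tau,v)$ with $\frac12\le\tau\le1$ and $(t-\tau,x-\tau v)\in\B$ have measure at most $8\eta_0$. By Lemma \ref{point} and Chebyshev's inequality, $F(t,x,\cdot)\gtrsim1$ on half of the unit ball. The claim follows.

By \eqref{Ginf}, $Q^+(F,F)\lesssim\lambda^{4/3}$. Integrating the equation along characteristics, with damping at the quiet times, gives
\[
F\le\Phi_0+C\lambda^{4/3+\eps}\quad\text{on }[0,T].
\]
Multiplying by $F$ and integrating in $v$, we get $\lambda^2\lesssim\lambda+\lambda^{4/3+\eps}$. Hence $\lambda\lesssim1$ and $F\le\Phi_0+C$.

If $T^*=\infty$, then \eqref{m5} is now bounded as $T\to\infty$, so all large times are quiet. If $T^*<\infty$, take $T_1=T^*$.
\end{proof}

By this lemma, the damping factor along a characteristic over a time $\tau$ is $\lesssim e^{-c\tau}$. In particular,
\begin{equation}\label{Duh}
F(t,x,v)\le\min\{1,Ce^{-ct}\}F_0(x-tv,v)+C\int_0^te^{-c\tau}Q^+(F,F)(t-\tau,x-\tau v,v)\,d\tau .
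\end{equation}

\begin{lemma}\label{poly}
For every $j\ge4$ we have $F\le\Phi_0+C_j\jv^{-j}$.
\end{lemma}

\begin{proof}
Let $m_j=\int\jv^jF\,dv$. Lemma \ref{damp} gives $F^2\lesssim\Phi_0^2+F$. Since $\jv^j\lesssim\langle v'\rangle^j+\langle v_*'\rangle^j$, \eqref{Ginf} yields
\begin{equation}\label{Qj}
\jv^jQ^+(F,F)\lesssim Q^+(\jv^jF,F)\lesssim1+m_{2j}.
\end{equation}
Apply Section \ref{smom} with $k=8j$. Then $m_{2j}\lesssim1+\zeta$ with $\zeta=\int\jv^{2j}E\,dv$, and $\norm{\zeta(t)}_{L^4}^4\le\bar\rho^3\iint\jv^kE\lesssim1$ by \eqref{X}. Integrating \eqref{Duh} against $\jv^{j-4}$ gives
\[
m_{j-4}(t,x)\lesssim1+\int_0^te^{-c\tau}\tau^{-3/4}\norm{\zeta(t-\tau)}_{L^4}\,d\tau\lesssim1 .
\]
As $j$ is arbitrary, every $m_j$ is bounded. Now use \eqref{Qj} and \eqref{Duh} again.
\end{proof}

\begin{lemma}\label{tail}
The bound \eqref{gauss} holds on $[0,T^*)$ for some $a_0\in(0,1/16]$.
\end{lemma}

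\begin{proof}
Let $n=n_0$, and choose $b\ge1$ with $F\le\Phi_0+b\jv^{-n}$. With $\theta(t)=\min\{t/T_1,1\}$ and $\alpha=(2-\theta)a_0$, set
\[
\Omega=(2+\theta)b\jv^{-n}e^{-\alpha|v|^2},\qquad z=(F-\Phi_0-\Omega)_+,\qquad G=F-z,\qquad W=e^{\alpha|v|^2}G .
\]
Then $W\le e^{|v|^2/8}\Phi_0+(2+\theta)b\jv^{-n}$. Since $W-G\le2a_0|v|^2W$, we have $\nu_W\le\nu_F+Ca_0\jv$. Conservation of energy gives $e^{\alpha|v|^2}Q^+(G,G)\le Q^+(W,W)$. So, by Lemma \ref{barrier},
\[
Q^+(G,G)\le\big(\tfrac12\nu_F+C_1a_0\jv+C_1\jv^{-1}\big)\Omega,
\]
with $C_1$ independent of $a_0$.

For $t<T_1$ we have $\partial_t\Omega\ge T_1^{-1}(\frac13+a_0|v|^2)\Omega$. For $t>T_1$ we have $\partial_t\Omega=0$ and $\nu_F\gtrsim\jv$. Hence there is $V_2$, independent of small $a_0$, such that
\[
Q^+(G,G)\le\nu_F\Omega+\partial_t\Omega\qquad\text{for }|v|\ge V_2 .
\]
Take $a_0$ so small that also $e^{2a_0V_2^2}\le2$. Then $z=0$ for $|v|\le V_2$. For the other velocities,
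\[
\T z\le Q^+(F,F)-Q^+(G,G)\le2Q^+(F,z).
\]
Lemma \ref{compare} gives $z=0$.

Thus $e^{a_0|v|^2}F$ is bounded in $L^1_v\cap L^2_v$. By conservation of energy and \eqref{Ginf}, $Q^+(F,F)\lesssim e^{-a_0|v|^2}$. Inserting this in \eqref{Duh} proves \eqref{gauss}.
\end{proof}

\section{Time decay}

By Lemma \ref{tail} and Lemma \ref{local}(ii), $T^*=\infty$ and $h\in C([0,\infty);\mathcal X_a)$ for all $a<a_0/2$. Fix any such $a>0$.

\subsection{Uniform convergence}

\begin{lemma}\label{conv}
We have $\sup_t\norm{h(t)}_+<\infty$, and $\sup_x|h(t,x,\cdot)|_+\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $h_0^t=h(0,x-tv,v)$. By \eqref{gauss}, $F\lesssim|h_0^t|+e^{-a_0|v|^2}$. Where the first term is the larger, $|h|\lesssim|h_0^t|$. Elsewhere $h^2\lesssim e^{-a_0|v|^2}\mu\phi^2$. The first claim now follows from \eqref{H}.

For the second, write
\[
\T h+\nu_Fh=Q^+(h,F+\mu)-\mu\nu_h .
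\]
By \eqref{Ginf} and \eqref{gauss}, the right side is $\lesssim|h|_1^{1/3}$ uniformly in $v$. By \eqref{Z} and \eqref{rho}, $|h|_1\lesssim Z^{1/4}$. So for each $V$,
\[
\sup_x\int_{|v|\le V}|h(t)|\,dv\le Ce^{-ct}+C_V\int_0^te^{-c\tau}\tau^{-1/4}\norm{Z(t-\tau)}_{L^1}^{1/12}\,d\tau .
\]
This tends to $0$ by Lemma \ref{L4}. Finally, $|h|\le\Psi(v):=C(\Phi_0+e^{-a_0|v|^2})$ with $|\Psi|_+<\infty$. The set where $|v|>V$ or $\Psi>V$ therefore contributes uniformly little to $|h|_+^2$ when $V$ is large. The rest contributes at most $C_V\int_{|v|\le V}|h|$.
\end{proof}

\subsection{Linear estimates}

We have $\T h+\mathcal Lh=G$, where $\mathcal L=\nu-K$ is the linearized operator, $G=Q(h,h)$ and $\PP G=0$. Hats denote the Fourier transform in $x$. Let $\nu_0=\frac12\inf\nu$ and $\varkappa=\min\{|\xi|,1\}$, and define
\[
\mathcal N(t,\xi)^2=|\hat h(t)|_w^2+\int_0^te^{-\nu_0(t-\tau)}|\hat h|_+^2\,d\tau,\qquad
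\G(t,\xi)^2=\int_0^te^{-\nu_0(t-\tau)}|\hat G|_-^2\,d\tau .
\]

\begin{lemma}\label{linear}
For some $c>0$,
\begin{align}
\mathcal N(t)&\lesssim e^{-c\varkappa^2t}|\hat h(0)|_w+\G(t)+\int_0^t\big(\varkappa e^{-c\varkappa^2(t-\tau)}+e^{-c(t-\tau)}\big)\G(\tau)\,d\tau,\label{lin1}\\
|\PP\hat h(t)|_w&\lesssim|\hat h(0)|_w+\int_0^t|\xi|e^{-c|\xi|^2(t-\tau)}\G(\tau)\,d\tau\qquad(|\xi|\le1).\label{lin2}
\end{align}
\end{lemma}

\begin{proof}
Split $K=K_1+K_2$ as in Lemma \ref{split}. Write $\hat h=h_1+h_2$, where
\begin{align*}
(\partial_t+iv\cdot\xi+\nu-K_1)h_1&=\hat G,&h_1(0)&=\hat h(0),\\
(\partial_t+iv\cdot\xi+\mathcal L)h_2&=K_2h_1,&h_2(0)&=0 .
\end{align*}
The energy estimate $\frac d{dt}|h_1|_w^2+|h_1|_+^2\le C|\hat G|_-^2$ gives
\[
|h_1(t)|_w^2+\frac12\int_0^te^{-\nu_0(t-\tau)}|h_1|_+^2\,d\tau\le e^{-\nu_0t}|\hat h(0)|_w^2+C\G(t)^2 .
\]
The source $K_2h_1$ lies in $\mathcal H=L^2(\mu^{-1}dv)$, whose norm dominates $|\cdot|_+$. For $|\xi|\ge1$ we estimate $h_2$ by Duhamel's formula and \eqref{U}.

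For $|\xi|\le1$ we use $\PP\hat G=0$ and $\PP\mathcal L=0$. They give $\partial_t\PP h_1=-\PP(iv\cdot\xi h_1)-\PP K_2h_1$. So $\tilde h=h_2+\PP h_1$ satisfies $\tilde h(0)=\PP\hat h(0)$ and
\[
(\partial_t+iv\cdot\xi+\mathcal L)\tilde h=\IP K_2h_1+iv\cdot\xi\,\PP h_1-\PP(iv\cdot\xi h_1).
\]
By \eqref{U},
\[
\norm{\tilde h(t)}_{\mathcal H}\lesssim e^{-c|\xi|^2t}|\hat h(0)|_w+\int_0^t\big(|\xi|e^{-c|\xi|^2(t-\tau)}+e^{-c(t-\tau)}\big)|h_1|_w\,d\tau .
\]
In both cases the bound, multiplied by $e^{ct}$, is nondecreasing. If $2c<\nu_0$, it therefore also controls the time integral in $\mathcal N$. This proves \eqref{lin1}. Since $\PP\hat h=\PP\tilde h$, the same formula and \eqref{PU} prove \eqref{lin2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Global existence and \eqref{gauss} have already been shown.

\begin{proof}[Proof of \eqref{decay}]
Let
\[
y_\ell(t)=\norm{|\xi|^\ell\mathcal N(t)}_{L^2_\xi},\qquad\gamma_\ell(t)=\norm{|\xi|^\ell\G(t)}_{L^2_\xi\cap L^{12}_\xi}.
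\]
The function $y_\ell$ is locally bounded. By \eqref{tame} and Lemma \ref{conv}, $\norm{|\xi|^\ell\G}_{L^\infty}\lesssim y_\ell$ and $\norm{\nabla^\ell G(t)}_-=o(1)\norm{\nabla^\ell h(t)}_+$ as $t\to\infty$. Interpolating between $L^2_\xi$ and $L^\infty_\xi$, we find for every $\eps>0$
\begin{equation}\label{small}
\gamma_\ell(t)\le\eps y_\ell(t)+C_\eps e^{-\nu_0t/2}.
\end{equation}

The $L^{12/5}$ norm of $|\xi|e^{-c|\xi|^2t}$ on the unit ball is $\lesssim(1+t)^{-9/8}$. So \eqref{lin1} and H\"older's inequality give
\[
y_0(t)\lesssim(1+t)^{-s/2}+\gamma_0(t)+\int_0^t(1+t-\tau)^{-9/8}\gamma_0(\tau)\,d\tau .
\]
Let $\beta=\min\{s,9/4\}$. Multiply by $(1+t)^{\beta/2}$, take the supremum over a finite interval, and absorb by \eqref{small}. The result is $y_0\lesssim(1+t)^{-\beta/2}$. By \eqref{bil}, $|\hat G|_-\lesssim\norm h_w\norm h_+$. Hence
\begin{equation}\label{Gsup}
\norm{\G(t)}_{L^\infty}\lesssim(1+t)^{-\beta},\qquad\int_0^t\norm{\G(\tau)}_{L^\infty}\,d\tau\lesssim(1+t)^{5/4-s/2}.
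\end{equation}

Now let $0\le\ell\le N$. In the first kernel of \eqref{lin1}, for $|\xi|\le1$ and $\tau\le t/2$, we put the factor $|\xi|^\ell$ on the kernel. By \eqref{Gsup}, this part is at most
\[
C(1+t)^{-5/4-\ell/2}\int_0^{t/2}\norm{\G}_{L^\infty}\,d\tau\lesssim(1+t)^{-(\ell+s)/2}.
\]
The initial term obeys the same bound. Therefore
\[
y_\ell(t)\lesssim(1+t)^{-(\ell+s)/2}+\gamma_\ell(t)+\int_{t/2}^t(1+t-\tau)^{-9/8}\gamma_\ell\,d\tau+\int_0^te^{-c(t-\tau)}\gamma_\ell\,d\tau .
\]
The same absorption gives $y_\ell\lesssim(1+t)^{-(\ell+s)/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{neg}]
Only $|\xi|\le1$ needs attention. For $s<5/2$, \eqref{lin2} and \eqref{Gsup} give
\[
\norm{\Lambda^{-s}\PP h(t)}_w\lesssim1+\int_0^t(1+t-\tau)^{-(5/4-s/2)}(1+\tau)^{-\beta}\,d\tau\lesssim1,
\]
because the two exponents are nonnegative and add up to at least $5/4$. For $s<3/2$ we use \eqref{lin1}. Its additional terms are bounded by \eqref{Gsup}, since $|\xi|^{-s}$ is square integrable on the unit ball.
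\end{proof}

\begin{proof}[Proof of \eqref{micro}]
The function $h^\perp=\IP h$ solves
\[
(\T+\mathcal L+\PP)h^\perp=G^\perp:=G-v\cdot\nabla_x\PP h+\PP(v\cdot\nabla_xh).
\]
As \eqref{decay} holds for every $a<a_0/2$, it also holds in the norm $\norm\cdot_+$. Interpolation gives $\sup_x|h|_+\lesssim(1+t)^{-3/4}$. So by \eqref{tame}, for $\ell\le N-1$,
\[
\norm{\nabla^\ell G^\perp(t)}_-^2\lesssim(1+t)^{-(\ell+1+s)}.
\]
Split $h^\perp$ as in the proof of Lemma \ref{linear}, with $\mathcal L+\PP$ and $K_2-\PP$ in place of $\mathcal L$ and $K_2$. By \eqref{gap}, $\mathcal L+\PP$ is coercive on $\mathcal H$. The energy estimates for the two parts give
\[
\norm{\nabla^\ell h^\perp(t)}_w^2\lesssim e^{-ct}+\int_0^te^{-c(t-\tau)}\norm{\nabla^\ell G^\perp}_-^2\,d\tau .
\]
This proves \eqref{micro} and completes the proof of Theorem \ref{main}.
\end{proof}

\appendix
\section{Analytic tools}

\subsection{Averages over lines and spheres}

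We use two known inequalities. The first is a Strichartz estimate for free transport in $\R^3$ \cite{CP,KT}, see also \cite{BBGL}:
\begin{equation}\label{Str}
\Big\|\int\psi(x-tv,v)\,dv\Big\|_{L^{5/3}_{t,x}}\lesssim\norm\psi_{L^{5/4}_{x,v}} .
\end{equation}
The second says that integration over great circles maps $L^{3/2}(\mathbb S^2)$ to $L^3(\mathbb S^2)$. Under central projection, this is the $L^{3/2}\to L^3$ bound for the planar Radon transform of Oberlin and Stein \cite{OS}.

\begin{lemma}\label{spheres}
Let $\varsigma_{z,r}$ be the uniform probability measure on the sphere in $\R^3$ with center $z$ and radius $r$. For every finite positive measure $\mathfrak m$ on the pairs $(z,r)$,
\[
\Big\|\int r\,\varsigma_{z,r}\,d\mathfrak m\Big\|_{L^2}^2\le\frac1{8\pi}\iint\frac{d\mathfrak m\,d\tilde{\mathfrak m}}{|z-\tilde z|}.
\]
\end{lemma}

\begin{proof}
The measure $\varsigma_{0,r}*\varsigma_{0,\tilde r}$ has density $(8\pi r\tilde r|y|)^{-1}$ on $|r-\tilde r|<|y|<r+\tilde r$, and vanishes elsewhere. Convolve the spheres with a nonnegative radial mollifier and expand the square. Mollification does not increase the superharmonic function $|y|^{-1}$. So the bound holds uniformly, and we pass to the limit.
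\end{proof}

\subsection{The gain term}

We use the weak form and Carleman's form \cite{Ca} of $Q^+$:
\begin{align}
Q^+(A,G)&=2\pi\iint A(u)G(u_*)\,|u-u_*|\;\varsigma_{\frac{u+u_*}2,\frac{|u-u_*|}2}\,dudu_*,\label{weak}\\
Q^+(A,G)(v)&=2\int\frac{A(u)}{|v-u|}\Big(\int_{v+(v-u)^\perp}G\Big)\,du .\label{Carl}
\end{align}
The estimate \eqref{Gpot} below goes back to Carleman. Unweighted Lebesgue bounds related to \eqref{Ginf} are studied in \cite{HJKL}.

\begin{lemma}
For $A,G\ge0$,
\begin{gather}
|Q^+(A,G)|_\infty\lesssim\big(|A|_2^2|A|_1\big)^{1/3}\big(|G|_2^2|G|_1\big)^{1/3},\label{Ginf}\\
\sup_z\int\frac{Q^+(A,G)}{|v-z|}\,dv\le4\pi|A|_1|G|_1,\label{Gpot}\\
|Q^+(A,G)|_2^2\lesssim|G|_1^2|A|_1\sup_z\int\frac{A(v)}{|v-z|}\,dv .\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
Fix $v$, and for $\sigma\in\mathbb S^2$ let $\alpha_A(\sigma)=\int_0^\infty A(v+r\sigma)r\,dr$. In polar coordinates, \eqref{Carl} pairs $\alpha_A$ with the great circle integrals of $\alpha_G$. Hence
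\[
Q^+(A,G)(v)\lesssim\norm{\alpha_A}_{L^{3/2}}\norm{\alpha_G}_{L^{3/2}} .
\]
Let $I_p(\sigma)=\int_0^\infty A(v+r\sigma)^pr^2\,dr$. Splitting at $r=r_0$ gives $\alpha_A\le(r_0I_2)^{1/2}+I_1/r_0$, so $\alpha_A\lesssim(I_1I_2)^{1/3}$. Cauchy--Schwarz on the sphere now proves \eqref{Ginf}.

The potential of $r\varsigma_{z,r}$ is at most $1$ by Newton's theorem, so \eqref{weak} gives \eqref{Gpot}. Lemma \ref{spheres} applied to \eqref{weak} gives \eqref{G2}.
\end{proof}

Let $|v|\ge1$, $n\ge4$ and $\theta\le1/2$. If $|u|\le\theta|v|$, the plane in \eqref{Carl} is at distance $p\ge\sqrt{1-\theta^2}\,|v|$ from the origin. The integral of $\langle\cdot\rangle^{-n}$ over it equals $2\pi\langle p\rangle^{2-n}/(n-2)$. So for $A\ge0$ supported in $\{|u|\le\theta|v|\}$,
\begin{equation}\label{plane}
Q^+(A,\langle\cdot\rangle^{-n})(v)\le\frac{C_*}n(1-\theta^2)^{-n/2}\jv^{1-n}|A|_1,
\end{equation}
with an absolute constant $C_*$.

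\begin{lemma}\label{barrier}
There is an absolute $n_0\ge10$ with the following property. Let $n\ge n_0$ and $0\le G\le\Phi+b\jv^{-n}$, where $\Phi\ge0$ and $\jv^j\Phi\in L^2$ for all $j$. Then
\[
Q^+(G,G)\le\tfrac12\nu_G\,b\jv^{-n}+C_{n,\Phi}(1+b)^2\jv^{4-2n}.
\]
\end{lemma}

\begin{proof}
For $|v|\le1$ use \eqref{Ginf}. For $|v|\ge1$, let the superscripts $<$ and $>$ denote restriction to $|u|\le|v|/n$ and to its complement. At $v$ we have $Q^+(G^<,G^<)=0$, so
\[
Q^+(G,G)\le2bQ^+(G^<,\langle\cdot\rangle^{-n})+2Q^+(G,\Phi^>)+Q^+(G^>,G^>).
\]
By \eqref{Ginf}, the last two terms are at most $C_{n,\Phi}(1+b)^2\jv^{4-2n}$. For the first, use \eqref{plane} with $\theta=1/n$ and the bound $\nu_G(v)\ge\pi|v|\,|G^<|_1$, and take $n_0$ large.
\end{proof}

\subsection{Weighted estimates and the linearized operator}

Since $w=w'w_*'/w_*$, Cauchy--Schwarz gives
\[
|wQ^+(h_1,h_2)|^2\lesssim\nu\iint B\,|(wh_1)'(wh_2)_*'|^2\,d\sigma dv_* .
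\]
Also $|\nu_{h_2}|\lesssim\nu|h_2|_w$. Exchanging pre- and post-collisional velocities, we obtain
\begin{equation}\label{bil}
|Q(h_1,h_2)|_-\lesssim|h_1|_+|h_2|_w+|h_1|_w|h_2|_+ .
\end{equation}
Leibniz's rule and the Gagliardo--Nirenberg inequalities for Hilbert-valued functions then give, for $\ell\ge0$,
\begin{equation}\label{tame}
\norm{\nabla^\ell Q(h,h)}_-\lesssim\sup_x|h|_+\norm{\nabla^\ell h}_+,\qquad
\int|\nabla^\ell Q(h,h)|_-\,dx\lesssim\norm h_+\norm{\nabla^\ell h}_+ .
\end{equation}

Let $\mathcal Lh=-Q(\mu,h)-Q(h,\mu)=\nu h-Kh$. We recall three classical facts; see \cite{EP,Gl,UY}. The first is the coercivity estimate, in the notation of Lemma \ref{point}:
\begin{equation}\label{gap}
\int\phi\,\mathcal L(\mu\phi)\,dv=\frac14\iiint B\mu\mu_*(\phi'+\phi_*'-\phi-\phi_*)^2\gtrsim|\phi^\perp|_{2,\nu\mu}^2 .
\end{equation}
The second is that $U(t)=e^{-t(iv\cdot\xi+\mathcal L)}$ satisfies, on $\mathcal H=L^2(\mu^{-1}dv)$ and with $\varkappa=\min\{|\xi|,1\}$,
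\begin{equation}\label{U}
\norm{U(t)}\lesssim e^{-c\varkappa^2t},\qquad\norm{U(t)\IP}\lesssim\varkappa e^{-c\varkappa^2t}+e^{-ct}.
\end{equation}
The third is Grad's estimate. The kernel of $\mu^{-1/2}K\mu^{1/2}$ is bounded by $Ck_{1/8}$, where for $\beta>0$
\[
k_\beta(v,u)=\Big(|v-u|+\frac1{|v-u|}\Big)\exp\Big(-\beta|v-u|^2-\beta\frac{(|v|^2-|u|^2)^2}{|v-u|^2}\Big),\qquad\int k_\beta\,du\le\frac{C_\beta}{\jv}.
\]

From \eqref{U} we also have, with a smaller $c$,
\begin{equation}\label{PU}
\norm{\PP U(t)\IP}\lesssim|\xi|e^{-c|\xi|^2t}\qquad(|\xi|\le1).
\end{equation}
For $t\le1/|\xi|$, integrate the identity $\partial_t\PP U=-\PP(iv\cdot\xi\,U)$. For $t\ge1/|\xi|$, use $e^{-ct}\lesssim|\xi|e^{-ct/2}$.

\begin{lemma}\label{split}
Let $0<a<1/4$. Then $K=K_1+K_2$, where $|K_1h|_w\le\frac14(\inf\nu)|h|_w$ and $\norm{K_2h}_{\mathcal H}\lesssim|h|_w$.
\end{lemma}

\begin{proof}
We have $2\big||v|^2-|u|^2\big|\le|v-u|^2+(|v|^2-|u|^2)^2/|v-u|^2$. So the kernel of $wKw^{-1}$ is bounded by $Ck_{a/2}$. By Schur's test, $K$ is bounded for $|\cdot|_w$, and $K_1=\one_{|v|>V}K$ has norm $O(V^{-1/2})$. Take $V$ large.
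\end{proof}

\subsection{Local solutions}

\begin{lemma}\label{compare}
Let $F$ be a solution on $[0,T]$. Suppose that $0\le z\le|F|$, that $z(0)=0$, and that $\T z\le C\jv z+2Q^+(|F|,z)$ along characteristics. Then $z=0$.
\end{lemma}

\begin{proof}
Let $\bar F=\sup_x|F|$ and $\bar z=\sup_xz$. For some $a>0$, $e^{a|v|^2}\bar F$ is bounded in $L^2_v$ on $[0,T]$. We have
\[
\bar z\le\tilde z:=\int_0^t\big(C\jv\bar z+2Q^+(\bar F,\bar z)\big)\,d\tau .
\]
Let $\psi=e^{a(1-t/T)|v|^2/2}$ and $I=\int\psi\tilde z\,dv$. Since $\psi'\le\psi\psi_*$ in a collision,
\[
\frac{dI}{dt}\le\int\Big(C'\jv-\frac a{2T}|v|^2\Big)\psi\tilde z\,dv\le C''I .
\]
As $I(0)=0$, we get $I=0$.
\end{proof}

\begin{lemma}\label{local}
Let $N\ge2$, $f_0\in L^2_vH^N_x$ and $F_0\ge0$.

{\rm(i)} There is a unique maximal solution. It is nonnegative and satisfies \eqref{H}.

{\rm(ii)} If $\sup_{t<T^*,x}|e^{a'|v|^2}F|_2<\infty$ for some $a'\in(0,1/4]$, then $T^*=\infty$ and $h\in C([0,\infty);\mathcal X_a)$ for every $a<a'$.
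\end{lemma}

\begin{proof}
We use the standard decreasing weight $w=e^{a(t)|v|^2}$, with $a(t)=a(0)-\kappa t\in(0,1/4]$ and any $\kappa>0$. In this proof $\norm\cdot_w$ and $\norm\cdot_\pm$ include all spatial derivatives up to order $N$. A solution of $\T h=G$ satisfies
\begin{equation}\label{loc}
\frac12\frac d{dt}\norm h_w^2+\kappa\norm{|v|h}_w^2\le\norm G_-\norm h_+ .
\end{equation}
On $[0,T]$ consider the norm $\norm h_{\mathcal Y}^2=\sup_t\norm h_w^2+\int_0^T\norm{\jv h}_w^2\,dt$. Then $\int_0^T\norm h_+^2\,dt\lesssim T^{1/2}\norm h_{\mathcal Y}^2$. By \eqref{bil}, \eqref{loc} and Sobolev embedding, the map that solves the transport equation with source $Q(h,h)-\mathcal Lh$ is a contraction on a ball of $\mathcal Y$ for small $T$. This gives existence and uniqueness. The time $T$ depends only on $\kappa$, a lower bound for $a(t)$, and $\norm{h(0)}_w$. Lemma \ref{compare}, applied to the negative part of $F$, gives $F\ge0$.

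Let $\eta$ be the integral in $v$ of $F\log(F/\mu)-F+\mu$, and let $j$ be its flux. The local $H$-theorem and the inequality $(p-p')\log(p/p')\ge4(\sqrt p-\sqrt{p'})^2$ give $\partial_t\eta+\operatorname{div}j+D\le0$. On a compact time interval, the Gaussian $L^2_v$ bound implies that $\eta$ is bounded and that $|j|\le V\eta+Ce^{-cV^2}$ for all $V\ge1$. With $\chi=e^{-|x|/V^2}$ we get
\[
\frac d{dt}\int\chi\eta\,dx+\int\chi D\,dx\le V^{-1}\int\chi\eta\,dx+CV^4e^{-cV^2}.
\]
Let $V\to\infty$. Since $p\log p-p+1\le(p-1)^2$, this proves \eqref{H}.

For (ii), fix $T<\infty$ and $0<a<a'$. Let $a(t)$ decrease linearly from $(a+a')/2$ to $a$ on $[0,T]$. By hypothesis $\sup_x|h|_+$ is bounded. So \eqref{bil} and \eqref{tame} bound the right side of \eqref{loc} by
\[
C\norm h_+^2\le\frac\kappa2\norm{|v|h}_w^2+C'\norm h_w^2 .
\]
By Gronwall's inequality $\norm h_w$ stays bounded. The local construction can therefore be repeated, with this weight, up to time $T$.
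\end{proof}

\end{document}
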